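\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA*}{Theorem~A}
\newtheorem*{theoremB*}{Theorem~B}
\newtheorem*{theoremC*}{Theorem~C}
\newtheorem*{theoremD*}{Theorem~D}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{definition*}{Definition}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\conv}{{\rm conv}}
\newcommand{\Proj}{{\rm Proj}}
\newcommand{\step}[1]{\smallskip\noindent{\it #1.}}

\title{Gaussian polytopes have cotype two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_1,X_2,\dots$ be independent standard Gaussian vectors in $\R^n$, and let $P_{N,n}$ be the convex hull of $\pm X_1,\dots,\pm X_N$. We prove that with probability at least $1-e^{-cn}$, simultaneously for all $N\geq n$, the space $(\R^n,\|\cdot\|_{P_{N,n}})$ has cotype $2$ with a {\it universal} constant:
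$$
\sum_{i=1}^k\|y_i\|_{P_{N,n}}^2\leq C^2\,\Exp_\sigma\Big\|\sum_{i=1}^k\sigma_iy_i\Big\|_{P_{N,n}}^2,
\qquad k\geq1,\quad y_1,\dots,y_k\in\R^n.
$$
This settles the three problems posed by Huang and Tikhomirov, who obtained finite cotype when $N/n$ is bounded away from $1$ and $\infty$. More generally, for a class of subgaussian distributions we show that every cotype constant of $P_{N,n}$ is equivalent to that of the $L_p$--centroid body, with $p=2+\log(N/n)$. For random sign polytopes, the cotype $q$ constant is of order $\min(n,p)^{1/q}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Given a sequence $X_1,X_2,\dots$ of independent copies of a random vector $X$ in $\R^n$, consider the polytopes
\begin{equation}\label{eq:poly}
P_{N,n}:=\conv\{\pm X_1,\dots,\pm X_N\},\qquad N\geq n.
\end{equation}
Since the work of Gluskin \cite{Gl81}, normed spaces with unit balls of this kind have been a main source of extremal examples in the local theory of Banach spaces. They are random quotients of $\ell_1^N$. The space $\ell_1^N$ has cotype $2$, but the property can be lost completely in a quotient, because every symmetric polytope is a linear image of a cross-polytope. This paper determines how much of it is lost in a random quotient.

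For a normed space ${\bf X}$ and $q\in[2,\infty)$, the {\it cotype $q$ constant} $C_q({\bf X})$ (see \cite{MP76}) is the least $C\in[1,\infty]$ such that all finite sequences $y_1,\dots,y_k$ in ${\bf X}$ satisfy
\begin{equation}\label{eq:cotype}
\Big(\sum_{i=1}^k\|y_i\|_{\bf X}^q\Big)^{1/q}\leq C\,\Big(\Exp_\sigma\Big\|\sum_{i=1}^k\sigma_iy_i\Big\|_{\bf X}^2\Big)^{1/2}.
\end{equation}
Here $\sigma$ is uniform on $\{-1,1\}^k$. By Jensen's inequality, \eqref{eq:cotype} implies the version with the $q$--th moment on the right, which is the one used in \cite{HT}. If $K$ is a compact convex origin-symmetric set, we write $\|\cdot\|_K$ for the norm on ${\rm span}\,K$ with unit ball $K$, and $C_q(K)$ for the cotype constant of that norm.

Huang and Tikhomirov \cite[Theorem~A]{HT} proved that if $X$ is standard Gaussian and $1<K\leq N/n\leq K'$, then with probability $1-O(1/n)$ the polytope $P_{N,n}$ has some finite cotype $q$, where both $q$ and the constant depend only on $K,K'$. They asked whether the restrictions on $N/n$ can be dropped, whether one can take $q=2+\varepsilon$, and whether random orthogonal projections of the cross-polytope $B_1^N$ have dimension-free cotype. Our first theorem answers all three questions, and does so with the smallest possible exponent.

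\begin{theoremA*}[Cotype two for any number of vertices]
There are universal constants $C,c>0$ such that the following holds for every $n\geq1$. If $X$ is a standard Gaussian vector in $\R^n$, then with probability at least $1-e^{-cn}$,
$$
\sup_{N\geq n}\,C_2(P_{N,n})\leq C.
$$
Moreover, if $N\geq n$ and $H$ is a uniform random $n$--dimensional subspace of $\R^N$, then the orthogonal projection of $B_1^N$ onto $H$ satisfies $C_2(\Proj_HB_1^N)\leq C$ with probability at least $1-e^{-cn}$.
\end{theoremA*}

\begin{remark*}
When $N/n$ is bounded, there is also a classical route to cotype $2$, which is not the one taken in \cite{HT}. By Kashin's theorem \cite{Kashin}, the kernel of the quotient map is then uniformly isomorphic to a Hilbert space. Quotients of $L_1$ by such subspaces have cotype $2$ by the work of Kisliakov \cite{Kis} and Pisier \cite{Pi78,Pi82}. That method needs a kernel which does not contain $\ell_1^m$ for large $m$. In our setting any $n+1$ of the vectors $X_j$ are linearly dependent, so the kernel contains an isometric copy of $\ell_1^m$ with $m=\lfloor N/(n+1)\rfloor$. The main point of Theorem~A is that the constant nevertheless stays bounded as $N/n\to\infty$. For other quotients of $L_1$ of cotype $2$ whose kernels contain $\ell_1$, see \cite{Bou,DKOS}.
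\end{remark*}

In the proportional regime, \cite[Theorem~B]{HT} bounds the Banach--Mazur distance $d_{BM}$ from a $k$--dimensional subspace to $\ell_\infty^k$ from below by $c(K,K')\,k^\alpha$, for a small universal $\alpha>0$. Theorem~A gives the correct exponent for every $N$.

\begin{theoremB*}[Distance from sections to the cube]
There is a universal constant $c>0$ such that for standard Gaussian $X$, with probability at least $1-e^{-cn}$, the following holds for all $N\geq n$ and $1\leq k\leq n$. Every $k$--dimensional subspace $E$ of $(\R^n,\|\cdot\|_{P_{N,n}})$ satisfies
$$
d_{BM}(E,\ell_\infty^k)\geq c\sqrt k,
$$
and if $k\leq cn$ then some $k$--dimensional subspace satisfies $d_{BM}(E,\ell_\infty^k)\leq2\sqrt k$.
\end{theoremB*}

\subsection{Local inhomogeneity in spaces of cotype two}
For a Banach space ${\bf X}$, let $D_{\bf X}(k)$ be the supremum of $d_{BM}(E,F)$ over pairs of $k$--dimensional subspaces of ${\bf X}$. John's theorem gives $D_{\bf X}(k)\leq k$. It was shown in \cite[Theorem~C]{HT} that this order is attained in a space of finite cotype. With Theorem~A as the input, the same construction gives the following.

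\begin{theoremC*}[Maximal inhomogeneity with cotype two]
There are $c>0$ and a separable Banach space ${\bf X}$ of cotype $2$ such that $ck\leq D_{\bf X}(k)\leq k$ for all $k\geq1$.
\end{theoremC*}

\subsection{Non-Gaussian vertices}
Theorem~A does not extend to all subgaussian vectors. It is a special case of a two-sided estimate which shows how the answer depends on the distribution. For $r\geq2$, the {\it $L_r$--centroid body} $Z_r(X)$ is the symmetric convex set with support function
$$
h_r(t):=\big(\Exp\,|\langle X,t\rangle|^r\big)^{1/r},\qquad t\in\R^n.
$$

\begin{definition*}[Regular vectors]
Let $\kappa\geq1$. A symmetric random vector $X$ in $\R^n$ with identity covariance is called $\kappa$--regular if
\begin{gather}
h_{r'}(t)\leq\kappa\sqrt{r'/r}\;h_r(t)\qquad\mbox{for all $r'\geq r\geq2$ and $t\in\R^n$},\label{eq:R1}\\
\Prob\{\|X\|_2<\sqrt n/\kappa\}\leq e^{-n/\kappa}.\label{eq:R2}
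\end{gather}
\end{definition*}

The standard Gaussian vector and the uniform vectors on $\{-1,1\}^n$ and on $\sqrt n\,S^{n-1}$ are $3$--regular (Lemma~\ref{lem:examples}).

\begin{theoremD*}[Cotype of polytopes and of centroid bodies]
For every $\kappa\geq1$ there are $C,c>0$ depending only on $\kappa$ such that, for every $\kappa$--regular vector $X$ in $\R^n$, the following holds with probability at least $1-e^{-cn}$. For all $N\geq n$ and all $q\in[2,\infty)$,
$$
c\;C_q\big(Z_p(X)\big)\leq C_q(P_{N,n})\leq C\;C_q\big(Z_p(X)\big),\qquad\mbox{where }\;p:=2+\log\frac Nn.
$$
\end{theoremD*}

Random polytopes are known to contain a multiple of $Z_p(X)$ under mild assumptions \cite{DGT,GKKMR}. The two bodies are in general far apart, however. In the Gaussian case $Z_p(X)$ is a Euclidean ball of radius of order $\sqrt p$, while the vectors $X_j$ have length of order $\sqrt n$.

\begin{corollary*}[Random sign polytopes]
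There are universal constants $C,c>0$ such that for $X$ uniform on $\{-1,1\}^n$, with probability at least $1-e^{-cn}$, for all $N\geq n$ and $q\in[2,\infty)$,
$$
c\,\min\Big(n,\,2+\log\frac Nn\Big)^{1/q}\leq C_q(P_{N,n})\leq C\,\min\Big(n,\,2+\log\frac Nn\Big)^{1/q}.
$$
\end{corollary*}

The lower bound in the corollary can also be read from the inclusions proved in \cite{GH,LPRT}.

\subsection{Outline of the argument}
Let $A$ be the matrix with columns $X_1,\dots,X_N$, so that $P_{N,n}=AB_1^N$. For an integer $s$ of order $\max(1,n/p)$, we compare $P_{N,n}$ with the smaller body
$$
Q:=A\big(B_1^N\cap s^{-1/2}B_2^N\big).
$$
In the Gaussian case, randomness is needed for two facts only: $Q$ is within a constant factor of an ellipsoid, and $\sqrt s\,\|v\|_2=O(\|v\|_1)$ for all $v\in\ker A$. Both are of a well-known kind. The first refines Gluskin's in-radius estimate \cite{Gl88}, and the second is the estimate of Kashin \cite{Kashin} and Garnaev--Gluskin \cite{GG}. We prove them in the generality required for Theorem~D.

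The new step, Proposition~\ref{prop:split}, is deterministic: the estimate on $\ker A$ alone implies $C_q(P_{N,n})=O(C_q(Q))$. Fix $y_1,\dots,y_k$, and let $\beta(\sigma)$ be a preimage of $\sum_i\sigma_iy_i$ of least $\ell_1$--norm. These coefficient vectors, the use of the kernel to control their non-linearity, and the idea of setting aside a small set $J$ of vertices all appear in \cite{HT}. As in Pisier's approach to quotients \cite{Pi82}, we replace $\beta$ by its linear part $\ell$, that is, by its Rademacher projection.

A four-point test on the discrete cube shows that $\beta-\ell$ is small in the Euclidean norm. This does not control its $\ell_1$--norm on all $N$ coordinates, but it does so on any $s$ of them. We therefore linearize only on the set $J$ of the $s$ coordinates where $\ell$ has the largest variance. Outside $J$, Khintchine's inequality forces $\beta$ itself to be small in the Euclidean norm. As a result, $\sum_i\sigma_iy_i$ splits into two sign combinations, one bounded in $\ell_1^J$ and the other bounded in the norm of $Q$. Each of them obeys a cotype inequality.

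\subsection{Open problems}
Condition \eqref{eq:R1} excludes distributions with exponential tails, and we do not know whether Theorem~D holds for them.

\begin{problem*}[Log-concave vertices]
Is it true that for every symmetric log-concave vector $X$ in $\R^n$, with high probability $C_q(P_{N,n})$ and $C_q(Z_p(X))$, $p=2+\log(N/n)$, are equivalent up to universal constants?
\end{problem*}

\section{Preliminaries}

\subsection{Notation and basic facts}
We write $B_r^m$ for the unit ball of $\ell_r^m$, and $[N]$ for $\{1,\dots,N\}$. For $v\in\R^N$ and $J\subset[N]$, the vector $v_J\in\R^N$ agrees with $v$ on $J$ and vanishes elsewhere. A vector is {\it $s$--sparse} if it has at most $s$ non-zero coordinates.

We will use the following elementary properties of cotype constants. They do not increase on passing to a subspace, they equal $1$ for Euclidean spaces, and $C_q(E)\leq d_{BM}(E,F)\,C_q(F)$. In particular, by John's theorem,
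\begin{equation}\label{eq:john}
1\leq C_q(E)\leq\sqrt n\qquad\mbox{whenever }\dim E\leq n.
\end{equation}
Further,
\begin{equation}\label{eq:basic}
C_q(\ell_\infty^k)\geq k^{1/q},\qquad C_q(E)\leq C_2(E)^{2/q}.
\end{equation}
The first inequality is seen on the standard basis. The second holds because $\max_i\|y_i\|\leq\Exp_\sigma\|\sum_i\sigma_iy_i\|$. Finally, we need Khintchine's inequality with Szarek's constant \cite{Sz}:
\begin{equation}\label{eq:khin}
\Big(\sum_ia_i^2\Big)^{1/2}\leq\sqrt2\;\Exp_\sigma\Big|\sum_i\sigma_ia_i\Big|,\qquad a_i\in\R.
\end{equation}

\begin{lemma}[Examples of regular vectors]\label{lem:examples}
The standard Gaussian vector $G$ in $\R^n$ and the uniform random vectors on $\{-1,1\}^n$ and on $\sqrt n\,S^{n-1}$ are $3$--regular.
\end{lemma}
\begin{proof}
For random signs, Bonami's inequality \cite{Bon} states that $h_{r'}\leq\sqrt{(r'-1)/(r-1)}\,h_r$, and the factor is at most $\sqrt{2r'/r}$. The same bound holds for $G$ by the central limit theorem. If $X$ is uniform on $\sqrt n\,S^{n-1}$, then $G$ has the law of $\zeta X$ for an independent variable $\zeta\geq0$. Thus $h_r(t)=\|\langle G,t\rangle\|_{L_r}/\|\zeta\|_{L_r}$, and \eqref{eq:R1} follows since $\|\zeta\|_{L_r}$ increases with $r$. Condition \eqref{eq:R2} is trivial except for $G$, where
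$$
\Prob\{\|G\|_2^2<n/9\}\leq e^{n/2}\,\Exp\,e^{-9\|G\|_2^2/2}=(e/10)^{n/2}\leq e^{-n/3}.
$$
\end{proof}

\subsection{Global objects}
From now on $X$ is $\kappa$--regular and $N\geq n$. Unless they are called universal, constants may depend on $\kappa$, and on nothing else.

\begin{itemize}
\item {\bf Constants $\gamma$ and $\theta$.} Put $\gamma:=2^{-12}\kappa^{-8}$, and fix $\theta\in(0,e^{-7}]$ with $12\,\theta\log(1/\theta)\leq\gamma$.
\item {\bf Parameters $p$ and $s$.} Put $p:=2+\log(N/n)$ and $s:=\lceil\theta n/p\rceil$.
\item {\bf Matrix $A$.} This is the $n\times N$ matrix whose $j$--th column is $X_j$.
\item {\bf Sets $Q$ and $Z_p$.} Put $Q:=A(B_1^N\cap s^{-1/2}B_2^N)\subset P_{N,n}$ and $Z_p:=Z_p(X)$.
\end{itemize}
The definitions give
\begin{equation}\label{eq:sp}
1\leq s\leq n,\qquad sp\geq\max(\theta n,p),\qquad\mbox{and}\qquad sp\leq2\theta n\;\mbox{ if }s\geq2.
\end{equation}
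Since $p\geq2$ and $\log(1/\theta)\geq7$, we have
$$
\log\frac{9eN}{s}\leq\log\frac{9eNp}{\theta n}\leq2p+1+\log\frac1\theta\leq p\log\frac1\theta.
$$
The function $x\mapsto(9eN/x)^x$ increases on $[1,N]$, and hence
\begin{equation}\label{eq:entropy}
\max\Big(N,\;9^s\binom Ns\Big)\leq\Big(\frac{9eN}s\Big)^s\leq\exp\big(sp\log(1/\theta)\big).
\end{equation}
Also, $h_2(t)=\|t\|_2$, so \eqref{eq:R1} implies
\begin{equation}\label{eq:Zball}
B_2^n\subset Z_p\subset\kappa\sqrt p\,B_2^n.
\end{equation}

\subsection{Functions of random signs}
Every $f:\{-1,1\}^k\to\R^N$ has a Walsh expansion $f=\sum_{S\subset[k]}\hat f(S)\chi_S$, where $\chi_S(\sigma)=\prod_{i\in S}\sigma_i$ and $\hat f(S)=\Exp\,\chi_Sf$. We call $\sum_i\sigma_i\hat f(\{i\})$ the {\it linear part} of $f$. The next lemma is in the spirit of linearity testing \cite{BLR}.

\begin{lemma}[A four-point test]\label{lem:test}
Let $\sigma,\sigma'$ be independent and uniform on $\{-1,1\}^k$. Form $\tau,\tau'$ from them by exchanging $\sigma_i$ and $\sigma_i'$ with probability $1/2$, independently for each $i$. Then $\tau,\tau'$ are independent and uniform, and $\sigma+\sigma'=\tau+\tau'$. If $f:\{-1,1\}^k\to\R^N$ has mean zero and linear part $\ell$, then
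$$
\Exp\,\|f(\sigma)-\ell(\sigma)\|_2^2\leq\frac12\,\Exp\,\|f(\sigma)+f(\sigma')-f(\tau)-f(\tau')\|_2^2.
$$
\end{lemma}
\begin{proof}
Any fixed set of exchanges preserves the joint law and the sum of $\sigma,\sigma'$. This proves the first assertion, and shows that
$\Exp\langle f(\sigma),f(\sigma')\rangle=\Exp\langle f(\tau),f(\tau')\rangle=0$.
The pairs $(\sigma_i,\tau_i)$, $i\leq k$, are independent, and each consists of two centered signs with $\Exp\,\sigma_i\tau_i=1/2$. Hence $\Exp\,\chi_S(\sigma)\chi_T(\tau)$ equals $2^{-|S|}$ if $S=T$ and vanishes otherwise. The same holds for $(\sigma,\tau')$, $(\sigma',\tau)$ and $(\sigma',\tau')$. Expanding the square, we get
$$
\Exp\,\|f(\sigma)+f(\sigma')-f(\tau)-f(\tau')\|_2^2
=\sum_{S\neq\emptyset}\big(4-8\cdot2^{-|S|}\big)\|\hat f(S)\|_2^2
\geq2\sum_{|S|\geq2}\|\hat f(S)\|_2^2.
$$
The last sum equals $\Exp\,\|f-\ell\|_2^2$.
\end{proof}

\subsection{Regular vector tuples}
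The three lemmas below contain all the estimates on $X_1,\dots,X_N$ that we need. Their proofs use standard methods.

\begin{lemma}[Outer estimate for $Q$]\label{lem:outer}
There is a constant $R\geq1$ such that $Q\subset R\,Z_p$ with probability at least $1-e^{-n}N^{-2}$.
\end{lemma}
\begin{proof}
Consider the seminorm
$$
\Phi(t):=\max_{|I|=s}\Big(\sum_{j\in I}\langle X_j,t\rangle^2\Big)^{1/2},\qquad t\in\R^n.
$$
For $j$ outside a maximizing set $I$ we have $|\langle X_j,t\rangle|\leq\Phi(t)/\sqrt s$. Thus, for $\beta\in B_1^N\cap s^{-1/2}B_2^N$,
\begin{equation}\label{eq:hQ}
\langle A\beta,t\rangle\leq\|\beta\|_2\,\Phi(t)+\|\beta\|_1\,\Phi(t)/\sqrt s\leq2\Phi(t)/\sqrt s.
\end{equation}

Fix $t$ with $h_p(t)\leq1$ and put $\xi:=\langle X,t\rangle$. For every integer $m\geq0$ we have $\Exp\,\xi^{2m}\leq\kappa^{2m}(1+2m/p)^m$. This follows from Jensen's inequality if $2m\leq p$, and from \eqref{eq:R1} otherwise. Using $x^m/m!\leq e^x$ with $x=p/2+m$, we obtain
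$$
\Exp\exp\Big(\frac{p\,\xi^2}{4e\kappa^2}\Big)\leq\sum_{m\geq0}\frac{(p+2m)^m}{(4e)^m\,m!}\leq e^{p/2}\sum_{m\geq0}2^{-m}\leq e^p.
$$
By independence, Markov's inequality and \eqref{eq:entropy}, for any $\lambda>0$,
$$
\Prob\big\{\Phi(t)^2>4e\kappa^2\lambda s\big\}\leq\binom Ns e^{(1-\lambda)sp}\leq\exp\big(-(\lambda-1-\log(1/\theta))\,sp\big).
$$
Take $\lambda:=3+\log(1/\theta)+5/\theta$. By \eqref{eq:sp} and the bound $\log N\leq n+p$, the probability is at most $e^{-5n-2p}\leq5^{-n}e^{-n}N^{-2}$.

The unit ball of the norm $h_p$ has a $1/2$--net, in that norm, with at most $5^n$ points. The supremum of a seminorm on the ball is at most twice its maximum on the net. So with the required probability $\Phi(t)\leq4\kappa\sqrt{e\lambda s}\,h_p(t)$ for all $t$. By \eqref{eq:hQ}, the lemma holds with $R:=8\kappa\sqrt{e\lambda}$.
\end{proof}

The next proof follows the small-ball method, as used for random polytopes in \cite{GKKMR}.

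\begin{lemma}[Inner estimate for $Q$]\label{lem:inner}
There are constants $L\geq1$ and $c_0>0$ such that, if $N\geq Ln$, then $c_0Z_p\subset Q$ with probability at least $1-e^{-n}N^{-2}$.
\end{lemma}
\begin{proof}
Put $\delta:=(n/N)^{1/4}$, and define $r$ by $(4\kappa^2)^{-r}=\delta$. If $L$ is large, then $2\leq r\leq p\leq8r\log(4\kappa^2)$. So \eqref{eq:R1} gives $h_r\geq2c_0h_p$ for a constant $c_0>0$. For $t\neq0$, symmetry and the Paley--Zygmund inequality for $|\langle X,t\rangle|^r$ give
\begin{equation}\label{eq:PZ}
\Prob\Big\{\langle X,t\rangle\geq\frac{h_r(t)}2\Big\}\geq\frac{(1-2^{-r})^2}2\Big(\frac{h_r(t)}{h_{2r}(t)}\Big)^{2r}\geq\frac14(2\kappa^2)^{-r}\geq\delta.
\end{equation}

Let
$$
\Xi:=\sup_F\Big|\frac1N\big|\{j\leq N:\;X_j\in F\}\big|-\Prob\{X\in F\}\Big|,
$$
where $F$ runs over the closed half-spaces of $\R^n$. This class has VC dimension $n+1$, and therefore $\Exp\,\Xi\leq C\sqrt{n/N}=C\delta^2$ for a universal $C$ \cite[Theorem~8.3.23]{Ver}. For large $L$ this is at most $\delta/4$. Changing one $X_j$ changes $\Xi$ by at most $1/N$, so the bounded differences inequality \cite[Theorem~2.9.1]{Ver} yields
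$$
\Prob\{\Xi>\delta/2\}\leq\exp(-N\delta^2/8)=\exp\big(-n\sqrt{N/n}/8\big)\leq e^{-n}N^{-2}.
$$
The last step holds for large $L$ because $n+2\log N\leq n(3+2\log(N/n))$.

Suppose that $\Xi\leq\delta/2$, and let $t\neq0$. By \eqref{eq:PZ}, at least $\delta N/2$ of the vectors $X_j$ satisfy $\langle X_j,t\rangle\geq c_0h_p(t)$. For large $L$ we have $\delta N/2\geq n\geq s$. The average of any $s$ of these vectors belongs to $Q$. Hence the support function of $Q$ is at least $c_0h_p$.
\end{proof}

The last lemma is the lower half of the restricted isometry property for a matrix with independent columns; compare \cite{ALPT}.

\begin{lemma}[Invertibility on sparse vectors]\label{lem:sparse}
Assume that $s\geq2$. With probability at least $1-3e^{-\gamma n/2}N^{-2}$, every $s$--sparse $\beta\in\R^N$ satisfies
$\|A\beta\|_2\geq\frac{\sqrt n}{2\kappa}\,\|\beta\|_2$.
\end{lemma}
\begin{proof}
Let $G,G'$ be independent standard Gaussian vectors in $\R^n$. By \eqref{eq:R1}, $h_{2m}(t)\leq\kappa\sqrt m\,\|t\|_2$ for $m\geq1$. Since $X$ is symmetric and $(2m)!\geq m!\,m^m$,
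\begin{equation}\label{eq:mgf}
\Exp\,e^{\langle X,t\rangle}\leq e^{\kappa^2\|t\|_2^2}=\Exp\,e^{\sqrt2\kappa\langle G,t\rangle},\qquad t\in\R^n.
\end{equation}
Let $\Gamma$ be the matrix $A^\top A$ with its diagonal replaced by zeros, and fix $\beta\in\R^N$ with $\|\beta\|_2=1$. If $I$ is a uniform random subset of $[N]$, then
$\langle\Gamma\beta,\beta\rangle=4\,\Exp_I\langle A\beta_I,A\beta_{I^c}\rangle$.
For fixed $I$, the vectors $A\beta_I$ and $A\beta_{I^c}$ are independent, and each satisfies \eqref{eq:mgf} in place of $X$. Applying Jensen's inequality and then \eqref{eq:mgf} twice, we get for $\lambda=\pm2^{-9}\kappa^{-6}$,
$$
\Exp\,e^{\lambda\langle\Gamma\beta,\beta\rangle}\leq\Exp\,e^{8\kappa^2\lambda\langle G,G'\rangle}=(1-64\kappa^4\lambda^2)^{-n/2}=(1-\gamma)^{-n/2}\leq e^{\gamma n}.
$$
As $|\lambda|/(4\kappa^2)=2\gamma$, it follows that
$$
\Prob\big\{|\langle\Gamma\beta,\beta\rangle|>n/(4\kappa^2)\big\}\leq2e^{-\gamma n}.
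$$

In the unit sphere of each $s$--dimensional coordinate subspace, choose a $1/4$--net with at most $9^s$ points. By \eqref{eq:sp}, \eqref{eq:entropy} and the choice of $\theta$, both $N$ and the total number of chosen points are at most $e^{\gamma n/6}$. Recall also \eqref{eq:R2}, and note that $\gamma\leq1/\kappa$. Outside an event of probability at most $3e^{-5\gamma n/6}\leq3e^{-\gamma n/2}N^{-2}$, we thus have $|\langle\Gamma\beta,\beta\rangle|\leq n/(4\kappa^2)$ at all chosen points, and $\|X_j\|_2^2\geq n/\kappa^2$ for all $j\leq N$.

The maximal absolute value of a quadratic form on a sphere is at most twice that on a $1/4$--net. Hence every $s$--sparse unit vector satisfies
$$
\|A\beta\|_2^2=\sum_j\beta_j^2\|X_j\|_2^2+\langle\Gamma\beta,\beta\rangle\geq\frac n{\kappa^2}-\frac n{2\kappa^2}\geq\frac{n}{4\kappa^2}.
$$
\end{proof}

Let $\Omega_N$ be the event on which we have the conclusion of Lemma~\ref{lem:outer}, that of Lemma~\ref{lem:inner} if $N\geq Ln$, and that of Lemma~\ref{lem:sparse} if $s\geq2$. For $n\geq6$,
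\begin{equation}\label{eq:Omega}
\Prob\Big(\bigcap_{N\geq n}\Omega_N\Big)\geq1-5e^{-\gamma n/2}\sum_{N\geq n}N^{-2}\geq1-e^{-\gamma n/2}.
\end{equation}

\section{Polytopes $P_{N,n}$}

In this section we show that on $\Omega_N$ the sets $P_{N,n}$ and $Q$ have equivalent cotype constants, and deduce the main theorems.

\subsection{Structure of the kernel of $A$}
We begin with a consequence of the preceding lemmas, obtained by an argument familiar from sparse recovery \cite{CRT}.

\begin{lemma}\label{lem:kernel}
There is a constant $a\geq1$ such that on $\Omega_N$,
$$
\sqrt s\,\|\beta\|_2\leq a\Big(\|\beta\|_1+\frac{\|A\beta\|_2}{\sqrt p}\Big)\qquad\mbox{for all }\beta\in\R^N.
$$
\end{lemma}
\begin{proof}
For $s=1$ this is clear, so let $s\geq2$. Let $I$ index the $s$ largest coordinates of $\beta$ in absolute value. The other coordinates are at most $\|\beta\|_1/s$ in absolute value, and so $\sqrt s\,\|\beta_{I^c}\|_2\leq\|\beta\|_1$. Thus $A\beta_{I^c}\in\|\beta\|_1\,Q$. Lemma~\ref{lem:outer} and \eqref{eq:Zball} give $\|A\beta_{I^c}\|_2\leq R\kappa\sqrt p\,\|\beta\|_1$. By Lemma~\ref{lem:sparse} and the bound $sp\leq n$,
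$$
\sqrt s\,\|\beta_I\|_2\leq\frac{2\kappa}{\sqrt p}\|A\beta_I\|_2\leq\frac{2\kappa}{\sqrt p}\|A\beta\|_2+2R\kappa^2\|\beta\|_1.
$$
The lemma follows with $a:=1+2R\kappa^2$.
\end{proof}

\subsection{Splitting of sign combinations}
The following proposition is the core of the paper. It applies to an arbitrary matrix, and its constants do not depend on the dimensions.

\begin{proposition}\label{prop:split}
Let $A$ be any $n\times N$ matrix, let $s\in[N]$ and $a\geq1$, and assume that
\begin{equation}\label{eq:kernel}
\sqrt s\,\|v\|_2\leq a\,\|v\|_1\qquad\mbox{for all }v\in\ker A.
\end{equation}
Put $P:=AB_1^N$ and $Q:=A(B_1^N\cap s^{-1/2}B_2^N)$. Let $y_1,\dots,y_k$ belong to the range of $A$, and let
$M:=(\Exp_\sigma\|\sum_i\sigma_iy_i\|_P^2)^{1/2}$.
Then one can write $y_i=Au_i+z_i$, where $u_1,\dots,u_k\in\R^N$ are supported on a common set of size $s$, and
\begin{equation}\label{eq:split}
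\Big(\sum_{i=1}^k\|u_i\|_1^2\Big)^{1/2}\leq6aM,\qquad
\Big(\Exp_\sigma\Big\|\sum_{i=1}^k\sigma_iz_i\Big\|_Q^2\Big)^{1/2}\leq8aM.
\end{equation}
Consequently, $C_q(P)\leq14\,a\,C_q(Q)$ for every $q\in[2,\infty)$.
\end{proposition}
\begin{proof}
For each $\sigma\in\{-1,1\}^k$ choose $\beta(\sigma)\in\R^N$ with
$$
A\beta(\sigma)=\sum_i\sigma_iy_i,\qquad\|\beta(\sigma)\|_1=\Big\|\sum_i\sigma_iy_i\Big\|_P.
$$
We make the choice so that $\beta(-\sigma)=-\beta(\sigma)$. Then $\Exp\,\beta=0$ and $\Exp\,\|\beta\|_1^2=M^2$. Let $\ell(\sigma)=\sum_i\sigma_ib_i$ be the linear part of $\beta$. Put $\rho:=aM/\sqrt s$.

\step{The non-linear part of $\beta$}
With $\sigma,\sigma',\tau,\tau'$ as in Lemma~\ref{lem:test}, let
$$
v:=\beta(\sigma)+\beta(\sigma')-\beta(\tau)-\beta(\tau').
$$
Since $\sigma+\sigma'=\tau+\tau'$, we have $Av=0$. By the triangle inequality, $\Exp\,\|v\|_1^2\leq16M^2$. Lemma~\ref{lem:test} and \eqref{eq:kernel} give
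\begin{equation}\label{eq:nonlinear}
\Exp\,\|\beta-\ell\|_2^2\leq\frac12\,\Exp\,\|v\|_2^2\leq8\rho^2.
\end{equation}
For $j\in[N]$ define
$$
w_j:=\big(\Exp\,\ell_j^2\big)^{1/2}=\Big(\sum_i(b_i)_j^2\Big)^{1/2},\qquad
m_j:=\Exp\,|\beta_j|,\qquad
d_j:=\big(\Exp\,(\beta_j-\ell_j)^2\big)^{1/2}.
$$
Each $\ell_j$ is a linear combination of independent signs, and $\Exp\,|\ell_j|\leq m_j+d_j$. Hence, by \eqref{eq:khin} and \eqref{eq:nonlinear},
\begin{equation}\label{eq:wmd}
w_j\leq\sqrt2\,(m_j+d_j),\qquad\sum_jm_j\leq M,\qquad\sum_jd_j^2\leq8\rho^2.
\end{equation}

\step{Coordinates of large variance}
Let $J\subset[N]$ index the $s$ largest of the numbers $w_j$. This set does not depend on $\sigma$. By \eqref{eq:wmd} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:head}
\sum_{j\in J}w_j\leq\sqrt2\,\big(M+\sqrt{8s}\,\rho\big)\leq6aM.
\end{equation}
Define $u_i:=(b_i)_J$ and $z_i:=y_i-Au_i$. Minkowski's inequality gives
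$$
\Big(\sum_i\|u_i\|_1^2\Big)^{1/2}=\Big(\sum_i\Big(\sum_{j\in J}|(b_i)_j|\Big)^2\Big)^{1/2}\leq\sum_{j\in J}w_j,
$$
which proves the first bound in \eqref{eq:split}.

\step{Coordinates of small variance}
Let $W:=(\sum_{j\notin J}w_j^2)^{1/2}$. By \eqref{eq:head}, $w_j\leq6aM/s$ for $j\notin J$. Multiply the first inequality in \eqref{eq:wmd} by $w_j$ and sum over $j\notin J$:
$$
W^2\leq\sqrt2\sum_{j\notin J}w_jm_j+\sqrt2\sum_{j\notin J}w_jd_j
\leq\frac{6\sqrt2\,aM^2}s+4\rho W\leq9\rho^2+4\rho W.
$$
Therefore
\begin{equation}\label{eq:tail}
W\leq(2+\sqrt{13})\,\rho\leq6\rho.
\end{equation}

\step{The remainder}
Let $\eta(\sigma):=\beta(\sigma)-\ell(\sigma)_J$. Then $A\eta(\sigma)=\sum_i\sigma_iz_i$, and by the definition of $Q$,
\begin{equation}\label{eq:Qnorm}
\Big\|\sum_i\sigma_iz_i\Big\|_Q^2\leq\max\big(\|\eta(\sigma)\|_1^2,\;s\,\|\eta(\sigma)\|_2^2\big).
\end{equation}
We estimate the two norms through two different decompositions of $\eta$. First, $\eta=\beta_{J^c}+(\beta-\ell)_J$. Thus $\|\eta\|_1\leq\|\beta\|_1+\sqrt s\,\|\beta-\ell\|_2$, and \eqref{eq:nonlinear} gives
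$$
\big(\Exp\,\|\eta\|_1^2\big)^{1/2}\leq M+\sqrt8\,aM\leq4aM.
$$
Second, $\eta=(\beta-\ell)+\ell_{J^c}$. The two summands involve disjoint sets of Walsh functions, so by \eqref{eq:nonlinear} and \eqref{eq:tail},
$$
s\,\Exp\,\|\eta\|_2^2=s\,\Exp\,\|\beta-\ell\|_2^2+sW^2\leq44\,a^2M^2.
$$
The expectation of \eqref{eq:Qnorm} is therefore at most $(16+44)a^2M^2\leq(8aM)^2$. This is the second bound in \eqref{eq:split}.

\step{The cotype inequality}
Since $Q\subset P$, we have $\|y_i\|_P\leq\|u_i\|_1+\|z_i\|_Q$. For $q\geq2$ we conclude that
$$
\Big(\sum_i\|y_i\|_P^q\Big)^{1/q}\leq\Big(\sum_i\|u_i\|_1^2\Big)^{1/2}+\Big(\sum_i\|z_i\|_Q^q\Big)^{1/q}
\leq6aM+8a\,C_q(Q)\,M\leq14\,a\,C_q(Q)\,M.
$$
\end{proof}

We return to the random matrix $A$. The converse estimate below is needed only for the lower bound in Theorem~D.

\begin{lemma}\label{lem:converse}
On $\Omega_N$ we have $C_q(Q)\leq a(1+R\kappa)\,C_q(P_{N,n})$ for all $q\in[2,\infty)$, where $a$ is the constant from Lemma~\ref{lem:kernel}.
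\end{lemma}
\begin{proof}
Let $y$ belong to the range of $A$. Applying Lemma~\ref{lem:kernel} to a preimage of $y$ of least $\ell_1$--norm, we get
$$
\|y\|_Q\leq a\big(\|y\|_{P_{N,n}}+\|y\|_2/\sqrt p\big).
$$
Hence, for $y_1,\dots,y_k$ in the range of $A$ and $Y:=\sum_i\sigma_iy_i$,
$$
\Big(\sum_i\|y_i\|_Q^q\Big)^{1/q}\leq a\,C_q(P_{N,n})\big(\Exp_\sigma\|Y\|_{P_{N,n}}^2\big)^{1/2}+\frac a{\sqrt p}\big(\Exp_\sigma\|Y\|_2^2\big)^{1/2}.
$$
To finish, note that $\|Y\|_{P_{N,n}}\leq\|Y\|_Q$, and that $\|Y\|_2\leq R\kappa\sqrt p\,\|Y\|_Q$ by Lemma~\ref{lem:outer} and \eqref{eq:Zball}.
\end{proof}

\subsection{Theorems~D, A and~B}

\begin{proof}[Proof of Theorem~D]
For $n\leq5$ the statement follows from \eqref{eq:john}. Let $n\geq6$. In view of \eqref{eq:Omega}, it is enough to prove the inequalities for a given $N$ on the event $\Omega_N$. There, Lemma~\ref{lem:kernel} implies \eqref{eq:kernel}, so Proposition~\ref{prop:split} and Lemma~\ref{lem:converse} give
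$$
\frac{C_q(Q)}{a(1+R\kappa)}\leq C_q(P_{N,n})\leq14\,a\,C_q(Q),\qquad q\in[2,\infty).
$$
It remains to compare $C_q(Q)$ with $C_q(Z_p)$.

If $N\geq Ln$, then $c_0Z_p\subset Q\subset RZ_p$, and the two constants differ by a factor of at most $R/c_0$.

If $N<Ln$, then $p\leq2+\log L$ and $N/s\leq Lp/\theta$. Since $N^{-1/2}B_2^N\subset B_1^N$,
$$
N^{-1/2}AB_2^N\subset Q\subset s^{-1/2}AB_2^N.
$$
The set $AB_2^N$ is an ellipsoid in the range of $A$, so $1\leq C_q(Q)\leq\sqrt{Lp/\theta}$. By \eqref{eq:Zball}, $1\leq C_q(Z_p)\leq\kappa\sqrt p$. Both quantities thus lie between $1$ and a constant depending only on $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
The standard Gaussian vector is $3$--regular, and its centroid bodies are Euclidean balls. Hence $C_2(Z_p)=1$ for every $p$, and the first assertion follows from Theorem~D.

For the second, note that $A$ has rank $n$ almost surely. By rotation invariance, its row space $H$ is a uniform random $n$--dimensional subspace of $\R^N$. Since $A=A\,\Proj_H$, the restriction of $A$ to $H$ is a linear isomorphism which maps $\Proj_HB_1^N$ onto $P_{N,n}$. The two normed spaces are therefore isometric.
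\end{proof}

\begin{proof}[Proof of Theorem~B]
On the event from Theorem~A, \eqref{eq:basic} gives
$$
\sqrt k\leq C_2(\ell_\infty^k)\leq d_{BM}(E,\ell_\infty^k)\,C_2(E)\leq C\,d_{BM}(E,\ell_\infty^k).
$$
By a theorem of Figiel, Lindenstrauss and Milman \cite{FLM}, there is a universal $c'>0$ such that an $n$--dimensional normed space ${\bf X}$ has, for each $k\leq c'n/C_2({\bf X})^2$, a subspace $E$ with $d_{BM}(E,\ell_2^k)\leq2$. As $d_{BM}(\ell_2^k,\ell_\infty^k)\leq\sqrt k$, the second assertion follows.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $X$ be uniform on $\{-1,1\}^n$, and put $m:=\min(n,p)$. By Theorem~D and Lemma~\ref{lem:examples}, it suffices to show that
$$
m^{1/q}/4\leq C_q(Z_p)\leq m^{1/q}.
$$
Bonami's inequality and the trivial bound $h_p(t)\leq\|t\|_1$ give $\|t\|_2\leq h_p(t)\leq\sqrt m\,\|t\|_2$. So $C_2(Z_p)\leq\sqrt m$, and the upper bound follows from \eqref{eq:basic}.

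Let $k:=\lfloor m\rfloor\geq m/2$. Averaging over the last $n-k$ coordinates of $X$, and then keeping a single pattern of the first $k$ signs, we find
$$
h_p(t)\geq\Big(\Exp_\sigma\Big|\sum_{i\leq k}\sigma_it_i\Big|^p\Big)^{1/p}\geq2^{-k/p}\sum_{i\leq k}|t_i|\geq\frac12\sum_{i\leq k}|t_i|.
$$
Together with $Z_p\subset B_\infty^n$, this shows that $\frac12B_\infty^k\subset Z_p\cap\R^k\subset B_\infty^k$. By \eqref{eq:basic}, $C_q(Z_p)\geq k^{1/q}/2\geq m^{1/q}/4$.
\end{proof}

\section{Proof of Theorem~C}

We follow the construction of \cite[Section~4]{HT}, with an $\ell_2$--sum. We use Gluskin's theorem for Gaussian polytopes \cite{Gl81,LMOT} in the form stated there: for universal constants $C'>1$, $c'>0$ and $N=\lceil C'n\rceil$, the spaces generated by two independent copies of $P_{N,n}$ are at Banach--Mazur distance at least $c'n$ with probability at least $1/2$. By Theorem~A, for all $n$ beyond a universal $n_0$ we can therefore choose $n$--dimensional spaces $E_n,F_n$ with
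$$
d_{BM}(E_n,F_n)\geq c'n,\qquad C_2(E_n)\leq C,\qquad C_2(F_n)\leq C.
$$
Let ${\bf X}$ be the $\ell_2$--direct sum of all the spaces $E_n$ and $F_n$, $n\geq n_0$. It is a separable Banach space. After squaring, both sides of \eqref{eq:cotype} with $q=2$ are additive over the summands, so $C_2({\bf X})\leq C$.

For $k\geq n_0$ the space ${\bf X}$ contains $E_k$ and $F_k$, whence $D_{\bf X}(k)\geq c'k$. For $k<n_0$ we have $D_{\bf X}(k)\geq1\geq k/n_0$. The upper bound $D_{\bf X}(k)\leq k$ follows from John's theorem.\qed

\end{document}
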